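\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Stability of large corners for the Muskat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that symmetric corners of any slope are stable for the Muskat equation in the critical Lipschitz norm. For every $s>0$, all data whose slope is uniformly close to $s\sgn(x)$ generate global solutions. These are smooth for $t>0$, stay close to a self-similar solution, and are unique among the solutions that do so.
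\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Muskat problem}
Consider two incompressible fluids of equal viscosity which fill a porous plane and move according to Darcy's law, with the heavier one below. If their interface is the graph of a function $f(\cdot,t)$, then in suitable units it solves \cite{CG}
\begin{equation}\label{Muskat}
\p_tf=\frac1\pi\int_\R\frac{\p_x\Delta_\alpha f}{1+(\Delta_\alpha f)^2}\,d\alpha,\qquad \Delta_\alpha f(x)=\frac{f(x)-f(x-\alpha)}{\alpha}.
\end{equation}
The equation is invariant under $f\mapsto\lambda^{-1}f(\lambda x,\lambda t)$, so the size of the slope is critical. Smooth solutions persist while the slope stays bounded and uniformly continuous \cite{CGSV}, but large ones can overturn and then become singular \cite{CCFGL,CCFG}. Global solutions are known for data of moderate size \cite{CCGS}, for monotone data \cite{DLL}, for data that are small in $\dot H^{3/2}$ \cite{CL,AN}, and when $\sup f_0'\cdot\sup(-f_0')<1$ \cite{Cam}. Local well-posedness holds for large $C^1$ data \cite{CNX}, and under a localized form of the last condition \cite{CCHNX}, which admits corners whose two slopes have product greater than $-1$.

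The corner $s|x|$ is invariant under scaling, and is the basic example of a large Lipschitz datum. Garc\'ia-Ju\'arez, G\'omez-Serrano, Nguyen and Pausader \cite{GGNP} constructed self-similar solutions issuing from it for small $s$, and followed them numerically up to $s=7$. The evolution of general small corners was described in \cite{GGHP}. For $s>1$ there is no small parameter, and the sign condition behind \cite{Cam,CCHNX} fails. Moreover, a profile alone would not settle the Cauchy problem. As Jia and \v Sver\'ak pointed out for the Navier--Stokes equations \cite{JS}, a large self-similar solution may be unstable, and this is a mechanism for non-uniqueness.

\subsection{Main result}
We show that no such instability occurs, whatever the slope.

For interfaces of linear growth the integral in \eqref{Muskat} diverges, but only by a rigid motion. We therefore prescribe the velocity up to a constant. With $z(x)=x+if(x,t)$, the equation becomes
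\begin{equation}\label{Vform}
\p_tf=\Im\{V(1+i\p_xf)\},\qquad V(x,t)=V(0,t)+\frac1\pi\int_\R\Big\{\frac1{z(x)-z(y)}-\frac1{z(0)-z(y)}\Big\}dy.
\end{equation}
A \emph{solution} on an interval $I\subset(0,\infty)$ is a function $f\in C^1(\R\times I)$ such that each $\p_x^nf$, $n\ge1$, is continuous and bounded on compact time intervals, and \eqref{Vform} holds for some continuous function $V(0,\cdot)$. The \emph{translates} $f(x+X(t),t)+Y(t)$ of a solution are again solutions. We say that $f$ has datum $f_0$ if $f(\cdot,t)\to f_0$ locally uniformly as $t\to0$.

\begin{theorem}\label{Main}
For every $s>0$ there is a smooth even function $F_s$, with $F_s''>0$, such that $tF_s(x/t)$ is a solution with datum $s|x|$. Let $k_s=F_s'$ and $0<\kappa<1$. There exists $\delta_*>0$, and for each $0<\delta\le\delta_*$ there exists $\varepsilon>0$, such that the following holds for all Lipschitz functions $f_0$ with
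\begin{equation}\label{data}
\|f_0'-s\sgn\|_{L^\infty}\le\varepsilon.
\end{equation}
\begin{enumerate}
\item There is a solution $f$ on $(0,\infty)$ with datum $f_0$, normalized by $f(0,t)=f_0(0)$ and $\p_xf(0,t)=0$, such that for all $t>0$ and $n\geq1$,
\[
\|\p_xf(t\,\cdot,t)-k_s\|_{L^\infty}\le\delta,\qquad\|\p_x^nf(\cdot,t)\|_{L^\infty}\le C_nt^{1-n}.
\]
\item If $\tilde f$ is a solution on $(0,T]$ with datum $f_0$, and $\inf_X\|\p_x\tilde f(t\cdot+X,t)-k_s\|_{L^\infty}<\delta_*$ for each $t$, then $\tilde f$ is a translate of $f$. The map $f_0\mapsto f$ is continuous for locally uniform convergence.
\item If two such data differ only on $[-\rho,\rho]$, the corresponding solutions satisfy
\[
\|\p_x(f_1-f_2)(\cdot,t)\|_{L^\infty}\le C(\rho/t)^{2-\kappa},\qquad t\ge\rho.
\]
\item The solution whose datum is a corner of slopes $s_-,s_+$ with $|s_\pm\mp s|\le\varepsilon$ is self-similar. If $f_0'(x)\to s_\pm$ as $x\to\pm\infty$, then $\p_xf(t\,\cdot,t)$ converges in $C^\infty_{loc}$, as $t\to\infty$, to the slope of this self-similar solution at time $1$. The same holds as $t\to0$ if $f_0'(x)\to s_\pm$ as $x\to0^\pm$.
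\end{enumerate}
\end{theorem}

\begin{remark}
$(i)$ The perturbation in \eqref{data} need not be symmetric, continuous or decaying. Downward corners follow from $f\mapsto-f$.
$(ii)$ The rate in $(3)$ is almost the rate $t^{-2}$ of $\p_xe^{-t|\nabla|}$ on integrable data.
$(iii)$ If $\int_1^\infty|f_0(x)-f_0(-x)|x^{-2}dx<\infty$, then after a horizontal translation of size $O(t\log(1/t))$ as $t\to0$, the slope solves the differentiated form of \eqref{Muskat} used in \cite{GGNP}; see Section \ref{secproof}. This logarithmic motion was found for small corners in \cite{GGHP}.
$(iv)$ We do not treat steep corners that are far from symmetric, and uniqueness is proved only in the class described in $(2)$.
\end{remark}

The proof rests on an exact identity. Write a perturbation of the interface as $\p_x\varphi$, and let $\Phi^\pm$ be the harmonic extensions of $\varphi$ to the two fluids. For the equation linearized at the self-similar solution we find
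\begin{equation}\label{intro}
\frac12\frac d{dt}\int_{\R^2}|\nabla\Phi|^2=-\int_{\text{interface}}\big\{(1-\vartheta)(\p_1\Phi^+)^2+(1+\vartheta)(\p_1\Phi^-)^2\big\}dx,
\end{equation}
where $\vartheta=(1+(\p_xf)^2)\Re V/\p_xf$. The convexity of the profile forces $|\vartheta|\le1$, so the linearized flow is a contraction for every $s$.

The energy in \eqref{intro} is the metric for which Otto \cite{Otto} described the problem as a gradient flow. Rellich identities were used to find Lyapunov functionals for the one-phase problem in \cite{AMS}. Our smoothing estimates adapt the nonlinear maximum principles of \cite{CV,CGSV}. Small self-similar solutions have also been constructed in three dimensions \cite{Na} and with surface tension \cite{AP,WY}. In contrast with Theorem \ref{Main}, acute corners can remain rigid when there is only one fluid \cite{APW}.

\subsection{Outline of the paper}
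Section \ref{secnot} fixes the notation. In Section \ref{secred} we state the intermediate results, prove the contraction identity, and deduce Theorem \ref{Main}. The profiles are built by continuation in $s$, and their stability is what allows the continuation to proceed. Section \ref{secquant} contains the remaining proofs.

\section{Notations}\label{secnot}

\subsection{General notations}
We write $h=\p_xf$, $V=b+ie$, $\jx=(1+x^2)^{1/2}$ and $D_f(x,y)=(f(x)-f(y))/(x-y)$. Singular integrals are principal values. By \emph{interpolation} we mean the following fact. If a function is $O(\epsilon)$ on a unit interval, $\epsilon\le1$, and all its derivatives are bounded there, then each derivative is $O(\epsilon^\theta)$ for every $\theta<1$.

For a solution $f$, set
\[
c_R(t)=V(0,t)-\frac1\pi\int_{-R}^R\frac{dy}{z(0)-z(y)}.
\]
Since $\Im\{z'(x)/(z(x)-z(y))\}=\p_x\arctan D_f$, equation \eqref{Vform} reads
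\begin{equation}\label{trunc}
\p_tf=\lim_{R\to\infty}\Big\{(\Re c_R)\p_xf+\Im c_R+\frac1\pi\int_{-R}^R\p_x\arctan D_f(x,y)\,dy\Big\}.
\end{equation}
The convergence is locally uniform, together with all $x$-derivatives. Equation \eqref{Muskat} is the case $c_R\to0$. A translation by $(X,Y)$ adds $\dot X+i\dot Y+O(1/R)$ to $c_R$. If $|h|\lesssim1$ and $|\p_xh|\lesssim1/t$, then
\begin{equation}\label{logV}
|V(x,t)-V(0,t)|\lesssim\log(2+|x|/t).
\end{equation}

\subsection{The linear operators}
Given $f_1,f_2$ with slopes bounded by $L$, define
\[
a(x,y)=\int_0^1\frac{d\lambda}{1+(\lambda D_{f_1}+(1-\lambda)D_{f_2})^2},\qquad K=a-(x-y)\p_xa,\qquad\mathcal Hw(x)=\frac1\pi\int_\R\frac{a(x,y)}{x-y}w(y)\,dy.
\]
Suppose that $f_1,f_2$ are solutions, that $w=f_1-f_2=O(\jx^{1/2})$, and that $c_{1,R}-c_{2,R}\to0$. Subtracting the two equations \eqref{trunc} gives $\p_tw=\mathcal Lw$, where
\begin{equation}\label{defL}
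\mathcal Lw=\beta\p_xw-\frac1\pi\int_\R\frac{w(x)-w(y)}{(x-y)^2}K\,dy,\qquad\beta=\lim_{R\to\infty}\Big\{\Re c_{1,R}+\frac1\pi\int_{-R}^R\frac{a}{x-y}dy\Big\}.
\end{equation}
For decaying $w$ we have $\mathcal Lw=\p_x(\beta w-\mathcal Hw)$. The drift $\beta$ obeys \eqref{logV} when both slopes satisfy the bounds required there, and
\[
\p_x\beta=\frac1\pi\int_\R\frac{(\p_x+\p_y)a}{x-y}\,dy.
\]
Differentiating \eqref{Vform} shows that the slope of a solution satisfies
\begin{equation}\label{slope}
\p_th=\mathcal Lh,\qquad\text{with}\quad f_1=f_2=f,\quad\beta=b,\quad\frac{K}{(x-y)^2}=\Re\frac{z'(x)}{(z(x)-z(y))^2}.
\end{equation}
The kernel $K$ is bounded. Also $|K-a|$ is controlled by the oscillations of $\p_xf_1$ and $\p_xf_2$ between $x$ and $y$, so $K\ge c(L)>0$ when these are small.

We use the following theorem \cite{CMM,CDM}. If $\Psi\in C^\infty(\R^n)$ and $g:\R\to\R^n$ is Lipschitz, then the kernel $\Psi(D_g)/(x-y)$ defines a bounded operator on $L^2$, with a bound depending only on $\Psi$ and $\|g'\|_\infty$. In particular $\mathcal H$ is bounded on $L^2$.

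\section{Reduction to a contraction estimate}\label{secred}

\subsection{Smoothing}

\begin{lemma}\label{Lsmooth}
\begin{enumerate}
\item Let $f_0'$ be smooth and bounded with all its derivatives. There is a solution with $f(\cdot,t_0)=f_0$ and $V(0,t)=0$, on a time interval whose length depends only on $\|f_0'\|_{W^{1,\infty}}$. It is even if $f_0$ is.
\item For each $L$ there is $\sigma_L>0$ with the following property. Let $f$ be a solution on $(0,T]$ with $|h|\le L$, and with $|h(x,t)-h(y,t)|\le\sigma_L$ for $|x-y|\le rt$. Then $\|\p_x^nf(\cdot,t)\|_\infty\le C(n,L,r)t^{1-n}$. The same holds on $[t_0,T]$, with constants depending also on the numbers $t_0^{n-1}\|\p_x^nf(\cdot,t_0)\|_\infty$.
\item If $s$ is small enough, the property that $f$ is convex and $|h|\le s$ propagates forward in time.
\end{enumerate}
\end{lemma}

\subsection{Convex profiles}
A \emph{profile of slope $s$} is an even function $F$ with $F(0)=0$, such that $f_*=tF(x/t)$ is a solution with $V(0,t)=0$ and datum $s|x|$. We write $k=F'$. When discussing a profile, $z$ and $V=b+ie$ are taken at $t=1$. Thus
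\begin{equation}\label{prof}
F-xk=bk+e,
\end{equation}
the function $b$ is odd, and $\Re c_R=0$.

\begin{lemma}\label{Ltail}
For a profile of slope $s$, as $x\to+\infty$,
\[
x^2k'(x)\to\frac{2s}{\pi(1+s^2)},\qquad b(x)\to\frac{2\arctan s}{\pi}\,\frac{s}{1+s^2}.
\]
The convergence is uniform on families of profiles for which $k$ is bounded in every $W^{n,\infty}$.
\end{lemma}

\begin{lemma}\label{Lflat}
A convex profile of slope $s>0$ satisfies $k'>0$ everywhere.
\end{lemma}

\begin{lemma}\label{Lcomp}
For convex profiles of slope at most $S$, the norms $\|k\|_{W^{n,\infty}}$ are bounded in terms of $n$ and $S$.
\end{lemma}

\begin{lemma}\label{Lsign}
A convex profile satisfies $|b|\le|k|/(1+k^2)$.
\end{lemma}

\subsection{Study of the linearized equation}
Let $F$ be a convex profile of slope $s>0$, or $F=0$. Denote its graph by $\Gamma$, and the regions above and below by $\Omega^\pm$. The Cauchy integral
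\begin{equation}\label{Cauchy}
\mathcal C(\zeta)=\frac1\pi\int_\R\Big\{\frac1{\zeta-z(y)}+\frac1{z(y)}\Big\}dy
\end{equation}
is holomorphic in $\Omega^\pm$, smooth up to $\Gamma$, and $O(\log(2+|\zeta|))$. Its boundary values are $\mathcal C^\pm=V\mp i/z'$.

Define
\[
N_t(\varphi)=\min\Big\{\int_{\R^2}|\nabla\Phi|^2:\ \Phi(x,f_*(x,t))=\varphi(x)\Big\},
\]
and denote the associated bilinear form by the same letter. After flattening the graph, the integrand becomes $(\p_1\Phi-k(x/t)\p_2\Phi)^2+(\p_2\Phi)^2$. Hence $N_t(\varphi)\simeq\|\varphi\|_{\dot H^{1/2}}^2$. Since $xk'$ is continuous and vanishes at infinity, $N_t$ is $C^1$ in $t$. Its derivative is the bounded form
\begin{equation}\label{Ndot}
\dot N_t(\varphi)=-2\int_{\R^2}\p_x\p_tf_*\,\p_1\Phi\,\p_2\Phi,
\end{equation}
where $\Phi$ is the minimizer in the original variables. Let $\mathcal H_*$ be the operator $\mathcal H$ for $f_1=f_2=f_*$. For a perturbation $v=\p_x\varphi$, the linearized equation is $\p_t\varphi=bv-\mathcal H_*v$. By scaling it is enough to work at $t=1$.

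\begin{proposition}\label{Plin}
Let $\varphi\in H^2$, with $v=\p_x\varphi$ and $\jx^{1/8}v\in H^1$. At $t=1$,
\begin{equation}\label{contr}
\tfrac12\dot N(\varphi)+N(\varphi,bv-\mathcal H_*v)\le0.
\end{equation}
Moreover, if $g=O(\log(2+|x|))$ is smooth and $g'$ is bounded, then
\begin{equation}\label{transp}
|N(\varphi,gv)|\le\tfrac12\big(\|g'\|_\infty+\|(gk)'\|_\infty\big)N(\varphi).
\end{equation}
\end{proposition}

\begin{proof}
By density we may take $\varphi\in C_c^\infty$. The minimizer $\Phi$ is bounded, harmonic off $\Gamma$, and vanishes on $\Gamma$ outside a compact set. Since $|k'|\lesssim\jx^{-1}$, boundary gradient estimates on dyadic annuli give $|\nabla\Phi(\zeta)|\lesssim\langle\zeta\rangle^{-1}$. This justifies all the contour integrations below.

The function $U=\p_1\Phi-i\p_2\Phi$ is holomorphic in $\Omega^\pm$. Write its boundary values as $A^\pm-iB^\pm$, and set $[A]=A^--A^+$ and $A^0=\frac12(A^++A^-)$, and similarly for other quantities. We have $A^\pm+kB^\pm=v$, so $[A]=-k[B]$. By Green's formula,
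\[
N(\varphi,\psi)=\int\omega\psi\,dx,\qquad\omega=[B-kA]=(1+k^2)[B].
\]
Write $(U^\pm)^2z'=R^\pm+iI^\pm$. Then $R=A^2-B^2+2kAB$ and $I=k(A^2-B^2)-2AB$, whence
\[
[R]=-2\omega B^0,\qquad[I]=-2\omega A^0.
\]
Stokes' theorem in $\Omega^+$ and in $\Omega^-$ gives
\begin{equation}\label{stokes}
2\int g\,\omega\,(B^0+iA^0)\,dx=i\int_{\R^2}g'(x)\,U^2.
\end{equation}
Since $v=A^0+kB^0$, applying this to $g$ and to $gk$ proves \eqref{transp}.

We now compute the left side of \eqref{contr}. By \eqref{Ndot} and the real part of \eqref{stokes} with $g=\p_tf_*=bk+e$,
\begin{equation}\label{id1}
\tfrac12\dot N(\varphi)+N(\varphi,bv)=\int\omega\,(bA^0-eB^0)\,dx.
\end{equation}
Next, $U^+-U^-=i\omega/z'$, so Cauchy's formula gives $U(\zeta)=-\frac1{2\pi}\int\omega(y)(\zeta-z(y))^{-1}dy$. Thus $A^0=-\frac12\mathcal H_*\omega$. The operator $\mathcal H_*$ is antisymmetric, $2vA=A^2+B^2+R$, and $\int R^\pm dx=0$ by Cauchy's theorem. Therefore
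\begin{equation}\label{id2}
N(\varphi,\mathcal H_*v)=2\int vA^0dx=\frac12\sum_\pm\int\big\{(A^\pm)^2+(B^\pm)^2\big\}dx.
\end{equation}
Finally, we apply Cauchy's theorem to $\mathcal CU^2$ on each side. The imaginary parts give
\[
\int\big\{bI^\pm+eR^\pm\mp\big((A^\pm)^2-(B^\pm)^2\big)\big\}dx=0,
\]
and the difference of these two identities is
\begin{equation}\label{id3}
\int\omega\,(bA^0+eB^0)\,dx=\frac12\sum_\pm\int\big\{(A^\pm)^2-(B^\pm)^2\big\}dx.
\end{equation}
We use \eqref{id3} to eliminate $e$ from \eqref{id1}, and subtract \eqref{id2}. The left side of \eqref{contr} then equals
\[
2\int b\,\omega A^0dx-\sum_\pm\int(A^\pm)^2dx.
\]
Write $b=\vartheta k/(1+k^2)$, where $|\vartheta|\le1$ by Lemma \ref{Lsign}. Then $2b\omega A^0=-\vartheta[A^2]$, and the last expression is
\[
-\int\big\{(1-\vartheta)(A^+)^2+(1+\vartheta)(A^-)^2\big\}dx\le0.\qedhere
\]
\end{proof}

\subsection{Solutions close to a profile}
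We keep $F$ fixed, and allow constants to depend on it. A solution is \emph{centered} if $h(0,t)=0$ and $f(0,t)$ is constant. When $F=0$ we also require that $f$ is even and $V(0,t)=0$. A solution is \emph{$\delta$-close} if $\|h(t\,\cdot,t)-k\|_\infty\le\delta$ at all times.

Let $f$ be centered and $\delta$-close on $(0,T]$, with $\delta$ small. Lemma \ref{Lsmooth}(2) applies, and interpolation gives the first of the bounds
\begin{equation}\label{close}
\|h(t\,\cdot,t)-k\|_{W^{3,\infty}}\lesssim\delta^{1/2},\qquad|V(0,t)|\lesssim\delta^{1/2},\qquad|\p_tf|\lesssim\log(2+|x|/t).
\end{equation}
For the second bound, when $s>0$, the centering and \eqref{slope} give
\begin{equation}\label{V0}
e(0,t)=0,\qquad b(0,t)\,\p_xh(0,t)=-\frac1\pi\int_\R\frac{h(y,t)}{y^2}K(0,y)\,dy.
\end{equation}
The right side vanishes for $f_*$, and $k'(0)>0$. The third bound follows from \eqref{logV}. By \eqref{close} and \eqref{V0}, the centered $\delta$-close solutions with $f(0,t)$ bounded form a compact set for locally uniform convergence on $\R\times[0,T]$.

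\begin{proposition}\label{Puniq}
Given $0<\kappa<1$, there is $\delta_1>0$ with the following property. If $f_1,f_2$ are centered $\delta_1$-close solutions on $(0,T]$ whose data differ only on $[-\rho,\rho]$, then
\[
\|\p_x(f_1-f_2)(\cdot,t)\|_\infty\lesssim(\rho/t)^{2-\kappa},\qquad\rho\le t\le T.
\]
In particular, $f_1=f_2$ if the data are equal.
\end{proposition}

\begin{proposition}\label{Pexist}
Let $s>0$ and $0<\delta\le\delta_1$. There is $\varepsilon>0$ such that every datum satisfying \eqref{data} generates a centered $\delta$-close solution on $(0,\infty)$.
\end{proposition}

\subsection{Proof of Theorem \ref{Main}}\label{secproof}
Let $\mathcal S$ be the set of $s>0$ for which a convex profile exists. We show that $\mathcal S=(0,\infty)$.

Suppose first that $s$ is small. We start at time $t_0$ from the slope $\frac{2s}\pi\arctan(x/t_0)$, with $f(0,t_0)=0$. Lemma \ref{Lsmooth} gives a global even convex solution with $|h|\le s$ and $V(0,t)=0$, and with bounds independent of $t_0$. Letting $t_0\to0$, we obtain a convex solution with datum $s|x|$ which is centered and $s$-close to $F=0$. By Proposition \ref{Puniq} it equals its rescalings. Hence $s\in\mathcal S$.

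The set $\mathcal S$ is closed in $(0,\infty)$. Indeed, Lemma \ref{Lcomp} allows us to pass to the limit in a sequence of convex profiles, and Lemma \ref{Ltail} shows that the limit has the expected slope.

To see that $\mathcal S$ is open, let $s\in\mathcal S$, with profile slope $k$, and let $s'$ be near $s$. Proposition \ref{Pexist} gives a centered $\delta$-close solution with datum $s'|x|$, where $\delta\to0$ as $s'\to s$. By Proposition \ref{Puniq} this solution is invariant under scaling and reflection. So, by \eqref{V0}, it comes from a profile $\tilde F$ of slope $s'$. These profiles have uniform bounds, and Lemma \ref{Ltail} gives $\tilde F''>0$ outside a fixed compact set. On this compact set $\tilde F''>0$ for $s'$ near $s$, by \eqref{close} and Lemma \ref{Lflat}. Thus $s'\in\mathcal S$, and the first assertion of the theorem follows.

Statements (1) and (3) are now Propositions \ref{Pexist} and \ref{Puniq}. For (2), take $\delta_*\ll\delta_1$ and $\varepsilon<s$. By Lemma \ref{Lsmooth}(2) and interpolation, $\p_x\tilde f(\cdot,t)$ has a unique zero $X_0(t)$. This zero is nondegenerate, hence $C^1$ in $t$. The function $\tilde f(\cdot,t)$ decreases before $X_0(t)$ and increases after it, while $f_0$ has a strict minimum at $0$. So $X_0(t)\to0$ as $t\to0$. The centered translate of $\tilde f$ therefore has datum $f_0$ and is $C\delta_*$-close, so it equals $f$. Continuous dependence follows from compactness and uniqueness. Statement (4) follows from uniqueness, and from continuous dependence applied to the data $\lambda^{-1}(f_0(\lambda x)-f_0(0))$. \qed

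\smallskip
For part $(iii)$ of the remark, note that $|a(0,y)-a(0,-y)|\lesssim|f(y)-f(-y)|/|y|$. Under the hypothesis made there, \eqref{close} shows that $\Re c_R(t)$ has a limit, which is $O(\log(2+1/t))$. A horizontal translation removes it.

\section{Quantitative analysis}\label{secquant}

\subsection{Proof of Lemma \ref{Lsmooth}}
Let $u=\p_x^nf$ and $M_n=\|u\|_\infty$, with $n\ge2$. After one differentiation of \eqref{trunc}, we may replace the window $|y|<R$ by $|y-x|<R$, and set $y=x-\alpha$. We then apply the chain rule to $\p_x^{n+1}\arctan\Delta_\alpha f$, and integrate by parts in $\alpha$ the term containing $\p_xu(x-\alpha)$. This gives
\begin{equation}\label{un}
\p_tu=b\,\p_xu-\frac1\pi\int_\R\frac{u(x)-u(x-\alpha)}{\alpha^2}K_n\,d\alpha+\mathcal R_n.
\end{equation}
Here $|K_n-a|$ is bounded by $C_n$ times the oscillation of $h$ between $x$ and $x-\alpha$. The remainder $\mathcal R_n$ is a finite sum of terms
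\[
\int_\R\Psi(\Delta_\alpha f)\prod_{i=1}^p\Delta_\alpha\p_x^{j_i}f\,d\alpha,\qquad p\ge2,\quad1\le j_i\le n-1,\quad\sum j_i=n+1,
\]
with $\Psi$ smooth. Since $\p_xb$ is bounded, we can follow the flow of $-b$. This shows that $M_n$ is locally Lipschitz, and that $M_n'$ is bounded above by the last two terms of \eqref{un} near the extrema of $u$. By translating a maximizing sequence we may argue as if $u(x)=M_n$ at some point $x$. There, with $\ell=4M_{n-1}/M_n$,
\begin{equation}\label{lower}
\int_\R\frac{u(x)-u(x-\alpha)}{\alpha^2}d\alpha\ge\frac1{\ell^2}\int_0^\ell\{u(x)-u(x-\alpha)\}d\alpha\ge\frac{\ell M_n-2M_{n-1}}{\ell^2}=\frac{M_n^2}{8M_{n-1}}.
\end{equation}

\emph{Proof of (2).} Suppose that $|h|\le L$, and that $h$ oscillates by at most $\sigma$ on intervals of length $r$. For small $\sigma$ we have $K_2\ge c$ on $|\alpha|\le r$, and
\[
|\mathcal R_2|\lesssim\int_\R|\Delta_\alpha h|^3d\alpha\lesssim\sigma M_2^2+r^{-2}.
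\]
If $\sigma=\sigma_L$ is small enough, \eqref{lower} yields
\begin{equation}\label{M2}
M_2'\le-cM_2^2+Cr^{-2}.
\end{equation}
Now let $n\ge3$. By scaling take $t=1$, and assume inductively that $M_j\lesssim1$ for $j<n$. Then $K_n\ge c$ for $|\alpha|\le c_n$. In $\mathcal R_n$, the factors with $j_i\le n-2$ are $O(\langle\alpha\rangle^{-1})$. There are at most two others, and they are $O(\min\{M_n,|\alpha|^{-1}\})$. So $|\mathcal R_n|\lesssim1+M_n$.

For all $n\ge2$ we conclude that $m=t^{n-1}M_n$ satisfies $tm'\le-cm^2+C$. This inequality gives a universal bound on $(0,T]$, and a bound in terms of $m(t_0)$ on $[t_0,T]$.

\emph{Proof of (1).} For smooth compactly supported data, \eqref{Muskat} has a unique local solution in $H^n$, $n\ge3$ \cite{CG}. It remains in $H^n$ as long as its slope is bounded with a fixed modulus of continuity \cite[Theorem 1.2]{CGSV}. While $M_1\le L$ we may take $r=\sigma_L/M_2$. Then \eqref{M2} gives $M_2'\lesssim M_2^2$, and \eqref{slope} gives $M_1'\lesssim M_2$. So the lifespan depends only on the initial values of $M_1$ and $M_2$, and all the $M_n$ are controlled. We apply this to $\chi(x/R)(f_0-f_0(0))$, where $\chi$ is an even cutoff. We translate the solutions so that $V(0,t)=0$, and let $R\to\infty$ along a subsequence.

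\emph{Proof of (3).} For small slopes $K\ge0$, so $M_1$ does not increase, by \eqref{slope}. Let $u=\p_x^2f$, suppose that $\mu=-\inf u>0$, and put $\tilde u=u+\mu\ge0$. At a minimum of $u$, the second term in \eqref{un} is at least $c\int\tilde u(x-\alpha)\alpha^{-2}d\alpha$. By Fubini's theorem,
\[
|\mathcal R_2|\lesssim\int_\R\min\Big\{M_2,\frac s{|\alpha|}\Big\}^2\Big(\mu+\frac1\alpha\int_0^\alpha\tilde u(x-\alpha')d\alpha'\Big)d\alpha\lesssim M_2\mu+s^2\int_\R\frac{\tilde u(x-\alpha)}{\alpha^2}d\alpha.
\]
For small $s$ we obtain $\mu'\lesssim M_2\mu$. Gronwall's inequality shows that convexity is preserved. \qed

\subsection{Analysis of the profiles}

\subsubsection{Proof of Lemma \ref{Ltail}}
By \eqref{slope},
\[
(x+b)k'=J(x):=\frac1\pi\int_\R\frac{k(x)-k(y)}{(x-y)^2}K\,dy.
\]
Since $J$ is bounded and $b=O(\log x)$, we have $|k'|\lesssim x^{-1}$ for large $x$. Interpolation gives $|k''|\lesssim x^{-9/10}$, and then $|J|\lesssim x^{-9/10}$. Repeating the argument, we find
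\[
|k'|\lesssim x^{-19/10},\qquad|k''|\lesssim x^{-3/2},\qquad|k-s|\lesssim x^{-9/10},\qquad|F-s|x||\lesssim\jx^{1/10}.
\]
The region $y>x/2$ therefore contributes $O(x^{-3/2})$ to $J$. In the remaining region we rescale $y$ by $x$, and use dominated convergence to replace $F$ by the corner:
\[
xJ(x)\to\frac{2s}\pi\Re\int_0^\infty\frac{(1+is)\,dy}{(1+is+y(1-is))^2}=\frac{2s}{\pi(1+s^2)}.
\]
The same bounds allow us to replace $F$ by the corner in $b=\lim_R\frac1\pi\int_{-R}^R\frac a{x-y}dy$. Therefore
\[
b(x)\to\frac1\pi\lim_{R\to\infty}\Re\Big\{-\frac{\log R}{1+is}+\frac{\log R-2i\arctan s}{1-is}\Big\}=\frac{2s\arctan s}{\pi(1+s^2)}.
\]
All the estimates depend only on the bounds for $k$. \qed

\subsubsection{Proof of Lemma \ref{Lflat}}
Suppose that $k'(x_0)=0$ for some $x_0\ge0$. Then $k''(x_0)=0$ as well. Set $m=k(x_0)\ge0$ and $D=D(\alpha)=D_F(x_0,x_0+\alpha)$. Define
\[
P(D)=\frac{(D-m)^2}{1+D^2},\qquad Q(D)=\big((D-m)P\big)'=P\cdot\frac{3+2mD+D^2}{1+D^2}.
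\]
Their derivatives are
\[
P'=\frac{2(D-m)(1+mD)}{(1+D^2)^2},\qquad Q'=\frac{2(D-m)\{3(1+mD)^2-(D-m)^2\}}{(1+D^2)^3}.
\]
For a profile, \eqref{trunc} expresses $F-xk$ as the renormalized integral in $y$ of
\begin{equation}\label{pos}
\frac1\pi\p_x\arctan D_F=\frac1\pi\,\frac{F(y)-F(x)-(y-x)k(x)}{|z(x)-z(y)|^2}.
\end{equation}
The first two $x$-derivatives of $F-xk$ vanish at $x_0$, and so do those of the numerator in \eqref{pos}. Differentiating once and twice, we obtain
\begin{equation}\label{two}
\int_\R P'(D)\frac{d\alpha}{\alpha^2}=0,\qquad\int_\R Q'(D)\frac{d\alpha}{\alpha^3}=0.
\end{equation}
We show that these identities are incompatible with convexity and evenness.

\emph{Step 1: the part to the left of $x_0$.} For $\alpha=-\xi<0$, put
\[
\ell(\xi)=\xi\,\big(D-k(x_0-\xi)\big)=\int_0^\xi\xi'k'(x_0-\xi')\,d\xi',\qquad\text{so that}\qquad\frac{dD}{d\xi}=-\frac\ell{\xi^2}.
\]
The function $\ell$ is nondecreasing, and tends to infinity by Lemma \ref{Ltail}. Let $\xi_0\geq0$ be its last zero, so that $D=m$ for $\xi\le\xi_0$. On $(\xi_0,\infty)$ define the positive measure $d\nu=-d(1/\ell)$. Integration by parts gives
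\begin{equation}\label{left}
\begin{split}
M&:=-\int_{-\infty}^0P'\frac{d\alpha}{\alpha^2}=\int\frac{dP}\ell=\int P\,d\nu>0,\\
\int_{-\infty}^0Q'\frac{d\alpha}{\alpha^3}&=\int\frac{dQ}{\xi\ell}=\int\frac Q\xi\,d\nu+\int\frac{d((m-D)P)}{\ell^2}=\int\Big\{\frac Q\xi+\frac{2(m-D)P}\ell\Big\}d\nu.
\end{split}
\end{equation}
The boundary terms at $\xi_0$ vanish. Indeed, $0\le m-D\le\int_0^\xi k'(x_0-\xi')d\xi'$. By H\"older's inequality, both $(m-D)^2/(\xi\ell)$ and $(m-D)^3/\ell^2$ are then at most $\int_0^\xi k'(x_0-\xi')\xi'^{-2}d\xi'$, which tends to $0$ as $\xi\downarrow\xi_0$.

Writing $D=\tan\phi$, we have
\[
Q/P=2+\cos2\phi+m\sin2\phi\ge2-\sqrt{1+m^2}.
\]
If $m\le\sqrt3$, then $Q\ge0$, and the second integral in \eqref{left} is positive. The same computation after the reflection $x\mapsto-x$ shows that $\int_0^\infty Q'\alpha^{-3}d\alpha>0$. This contradicts \eqref{two}.

From now on $m>\sqrt3$. The identities \eqref{two} are homogeneous under dilations of the graph, so we may assume $2x_0=1$. For $\xi\le1$ we have $D\ge0$, hence $Q\ge0$. Since $\sqrt{1+m^2}-2\le m^2/7$, the second integral in \eqref{left} is at least $-m^2M/7$. Thus \eqref{two} implies
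\begin{equation}\label{right}
\int_0^\infty\Big\{P'-\frac{2Q'}{m^2\alpha}\Big\}\frac{d\alpha}{\alpha^2}\ge\frac57M.
\end{equation}

\emph{Step 2: reflection.} Fix $\alpha>0$, and let $D=D(\alpha)\ge m$. Put $\lambda(\xi)=-D(-\xi)$, which increases from $\lambda(1)=0$. By evenness,
\[
\lambda_\alpha:=\lambda(1+\alpha)=\frac{\alpha D}{1+\alpha}.
\]
Since $\ell(1)=m$, an integration by parts gives
\[
\int_1^{1+\alpha}(\lambda_\alpha-\lambda)\,d\nu=\frac{\lambda_\alpha}m-\int_1^{1+\alpha}\frac{d\xi}{\xi^2}=\lambda_\alpha\frac{D-m}{mD}.
\]
On this interval $P(-\lambda)\ge m^2/(1+\lambda^2)$, and $(\lambda_\alpha-\lambda)(1+\lambda^2)\le\lambda_\alpha+\frac4{27}\lambda_\alpha^3$. Hence
\[
M\ge\frac{m(D-m)}{D\,(1+\frac4{27}\lambda_\alpha^2)}.
\]
We also have $\frac{D(1+mD)}{m(1+D^2)}\le1+\frac1{4m^2}\le\frac{13}{12}$. Together these give
\begin{equation}\label{Pbound}
0\le P'(D)\le\frac{13}6M\Big\{\frac1{D^2}+\frac4{27}\frac{\alpha^2}{(1+\alpha)^2}\Big\}.
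\end{equation}

\emph{Step 3: conclusion.} For $D\ge m$ we have $D-m\le(1+mD)/\sqrt3$. Therefore
\[
Q'\ge\frac83\,\frac{1+mD}{1+D^2}P'\ge\frac{8m}{3D}P'.
\]
Let $u=m/D\in(0,1]$ and $\tau=16/(3m^2\alpha)$. The bracket in \eqref{right} is at most $P'(1-\tau u)_+$. Moreover,
\[
\int_0^\infty\sup_{0<u\le1}u^2(1-\tau u)_+\,d\tau=\int_0^{2/3}(1-\tau)\,d\tau+\int_{2/3}^\infty\frac{4\,d\tau}{27\tau^2}=\frac23.
\]
By \eqref{Pbound}, the left side of \eqref{right} is therefore at most
\[
\frac{13}6M\Big\{\frac3{16}\cdot\frac23+\frac4{27}\Big\}=\Big(\frac{13}{48}+\frac{26}{81}\Big)M<\frac35M.
\]
This contradicts \eqref{right}. \qed

\subsubsection{Proof of Lemma \ref{Lcomp}}
Constants here depend only on $S$. For $R\ge1$, let $G_R(x)$ be the integral of \eqref{pos} over $|y|\le2R$. By convexity $G_R\ge0$. Integrating first in $x$ gives $\int_{-R}^RG_R\le4R$. By \eqref{Vform}, and since $\Re c_{2R}=0$,
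\begin{equation}\label{GR}
F-xk=G_R+\Im c_{2R}+O(1),\qquad|x|\le R.
\end{equation}
The function $F-xk$ is nonincreasing for $x\ge0$. Its value at $R$ is at least $\Im c_{2R}-C$. Its value at $R/2$ is at most its mean over $[0,R/2]$, hence at most $\Im c_{2R}+C$. Thus $\int_{R/2}^Rxk'\,dx\le C$, and summing over dyadic scales gives $s-k(x)\lesssim1/x$ for $x\ge1$.

Next, $|F-xk|\lesssim R$ on $[-R,R]$. Averaging \eqref{GR} gives $|c_{2R}|\lesssim R$, and then $G_R\lesssim R$ on $[-R,R]$. On the other hand, for $|x|\le R$ and $0<r<1$, convexity gives
\[
G_R(x)\gtrsim\big(k(x+r)-k(x)\big)\int_r^1\frac{\alpha-r}{\alpha^2}\,d\alpha.
\]
The last integral diverges as $r\to0$. With the bound on the tails, this shows that $k$ has a modulus of continuity depending only on $S$. Lemma \ref{Lsmooth}(2) concludes the proof. \qed

\subsubsection{Proof of Lemma \ref{Lsign}}
We may assume $s>0$, and by symmetry $x>0$. Write $\mathcal C=p+iq$ in \eqref{Cauchy}. The harmonic function $p$ vanishes on the vertical axis, and its boundary values are
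\[
p^\pm=b\mp\frac k{1+k^2}.
\]
We must show that $p^+\le0\le p^-$ on the right half of $\Gamma$. By Lemma \ref{Ltail}, these inequalities hold for large $x$.

Equation \eqref{prof} says that $q^\pm+kp^\pm=F-xk\mp1$. We differentiate it along $\Gamma$ and use the Cauchy--Riemann equations. With $\p_n=\p_2-k\p_1$, this gives
\begin{equation}\label{oblique}
\p_np^\pm-k\frac{dp^\pm}{dx}=(x+p^\pm)k'.
\end{equation}
Since $p$ grows at most logarithmically, the Phragm\'en--Lindel\"of principle applies in the right halves of $\Omega^\pm$. Recall that $k'>0$, by Lemma \ref{Lflat}.

If $p^+$ were positive somewhere, then $p$ would attain a positive maximum over the right half of $\Omega^+$ at a point of $\Gamma$. There the left side of \eqref{oblique} is nonpositive and the right side is positive. So $p^+\le0$.

Next, $u=x+p$ is harmonic in $\Omega^+$, and on $\Gamma$ it satisfies
\[
\p_nu-k\frac{du}{dx}=uk'-2k.
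\]
At a negative minimum on $\Gamma$ the left side would be nonnegative and the right side negative. So $x+p^+\ge0$, and consequently $x+p^->0$.

Finally, suppose that $p$ had a negative minimum over the right half of $\Omega^-$, attained on $\Gamma$. Since $\p_n$ points out of $\Omega^-$, the left side of \eqref{oblique} would be nonpositive there, while the right side is positive. So $p^-\ge0$. \qed

\subsection{A barrier far from the corner}
The kernel $K$ can be negative only when $x$ and $y$ are separated by the corner, or are near it. Far from the corner this allows a comparison argument. For $\Lambda,\epsilon'>0$ and $0<\gamma\le3/4$, let
\[
\Theta(x,t)=t^{1/4}\big(\Lambda|x|^{-\gamma}+\epsilon'|x|^{3/4}\big).
\]

\begin{lemma}\label{Lbar}
Let $\p_tw=\mathcal Lw$, where $|\p_xf_j|\lesssim1$ and $|\p_x^2f_j|\lesssim1/t$. Suppose that at a point $(x,t)$ we have $|\beta|\lesssim\log(x/t)$, and $K(x,y)\ge0$ for $y\ge x/2$. Suppose also that $w-\Theta$ attains at $(x,t)$ its maximum over $y\ge x/2$ and over earlier times. If $x/t$ is larger than a constant independent of $\Lambda$ and $\epsilon'$, then
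\[
\frac{\Theta(x,t)}t\lesssim\int_{-\infty}^{x/2}\frac{|w(x,t)-w(y,t)|}{(x-y)^2}\,dy.
\]
\end{lemma}

\begin{proof}
At this point $\p_tw\ge\Theta/(4t)$ and $\p_xw=\p_x\Theta=O(\Theta/x)$. Also $w(x)-w(y)\ge\Theta(x)-\Theta(y)$ for $y\ge x/2$. Since $|K(x,y)-K(x,x)|\lesssim\min\{1,|x-y|/t\}$, Taylor's formula gives
\[
|\beta\p_x\Theta|+\Big|\int_{x/2}^\infty\frac{\Theta(x)-\Theta(y)}{(x-y)^2}K\,dy\Big|\lesssim\frac\Theta x\log\frac xt.
\]
For large $x/t$ this is negligible compared with $\Theta/t$, and the claim follows from \eqref{defL}.
\end{proof}

\subsection{Proof of Proposition \ref{Puniq}}
Let $\eta=\delta_1^{1/3}$, and let $w_0$ be the difference of the data. In Steps 1 and 2 we fix a time in $[\rho,T]$ and rescale it to $1$. Thus $\rho\le1$, and we consider $0<t\le1$.

\emph{Step 1: the relative position.} By \eqref{close}, $|f_1-f_2|\lesssim\log(2+|x|)$. Hence
\[
|D_{f_1}-D_{f_2}|(0,y)\lesssim\min\{\delta_1,|y|^{-1/2}\}.
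\]
Using also \eqref{close} on $|y|\le t$, we see that $c(t)=\lim_R(c_{1,R}-c_{2,R})$ exists, and that $|c(t)|\lesssim\eta\log(2/t)$. We replace $f_2$ by its translate with $X+iY=\int_0^tc$. This operation does not depend on the time chosen for the rescaling.

Now $w=f_1-f_2$ solves $\p_tw=\mathcal Lw$, with
\begin{equation}\label{wbeta}
|w-w_0|\lesssim t\log(2+\jx/t),\qquad|\beta|\lesssim\log(2+\jx/t).
\end{equation}
To bound $\beta(0,t)$ we compare it with $b_1(0,t)$, in the same way as for $c(t)$, and then use \eqref{logV}. At $t=1$ the translation is $O(\delta_1^{1/2})$. So, writing $b$ for the drift of the profile, we have at that time
\begin{equation}\label{small}
\|\p_xf_j-k\|_{W^{2,\infty}}+|(\beta-b)(0)|+\|\p_x(\beta-b)\|_\infty\lesssim\eta.
\end{equation}

\emph{Step 2: spatial decay.} We claim that
\begin{equation}\label{decay}
|w(x,t)|\lesssim\jx^{-3/4},\qquad0<t\le1.
\end{equation}
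Take $\gamma=3/4$ in $\Theta$. By \eqref{wbeta}, $|w|\lesssim1$ on $|x|\le1$, and $|w|\lesssim t^{1/2}|x|^{1/2}$ on $|x|\ge1$. Hence $|w|<\Theta$ on $|x|\ge1$ when $t$ is small or $|x|$ is large. Given $R$, the same holds on $1\le|x|\le R$ once $\Lambda$ is large.

If $|w|<\Theta$ fails somewhere on $|x|\ge1$, there is thus a first contact point, with $|x|>R$. By symmetry, suppose that $x>R$ and $w=\Theta$ there. For large $R$ both slopes are close to $s$ on $[R/2,\infty)$, so $K(x,y)\ge0$ for $y\ge x/2$. Lemma \ref{Lbar} gives
\[
\frac\Theta t\lesssim\frac\Theta x+\frac1{x^2}.
\]
Since $\Theta/t\ge\Lambda x^{-3/4}$ and $t\le1$, this is false for large $R$ and $\Lambda$. Letting $\epsilon'\to0$ proves \eqref{decay}.

\emph{Step 3: the potential.} We return to the original time variable. Let $\mu=\int w_0=O(\rho^2)$. Fix a smooth function $\chi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and define
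\[
\varphi(x,t)=\int_{-\infty}^xw_0-\mu\chi(x/t)+\int_0^t(\beta w-\mathcal Hw)\,dt'.
\]
The time integral converges in $L^2$, by \eqref{wbeta} and \eqref{decay}. Its $x$-derivative is $w-w_0$, so
\[
v:=\p_x\varphi=w-\mu t^{-1}\chi'(x/t).
\]
By interpolation, all derivatives of $w$ are $O(\jx^{-2/3})$ on compact subintervals of $[\rho,T]$. Hence $\varphi\in C^1([\rho,T];H^2)$ and $\jx^{1/8}v\in H^1$. Moreover,
\[
\p_t\varphi=\beta v-\mathcal Hv+r,\qquad r=\mu\big\{(\beta-\mathcal H)\big(t^{-1}\chi'(\cdot/t)\big)+xt^{-2}\chi'(x/t)\big\}.
\]
Define
\[
\mathcal E(t)=N_t(\varphi)+\eta\,t\|v\|_2^2.
\]
This quantity scales like the fourth power of a length. Steps 1 and 2, applied at time $\rho$, give $\mathcal E(\rho)\lesssim\rho^4$.

\emph{Step 4: the energy estimate.} To estimate $\mathcal E'$ we again rescale the time to $1$. Then $\|r\|_{H^1}\lesssim\rho^2$.

The difference between $a$ and its value for $f_*$ is a sum of terms $\Psi(D_{f_1},D_{f_2},D_{f_*})D_{f_j-f_*}$, with $\Psi$ smooth. By \eqref{small} and the theorem quoted in Section \ref{secnot}, $\mathcal H-\mathcal H_*$ has norm $O(\eta)$ on $L^2$. The commutator $[\p_x,\mathcal H]$ has kernel $\frac1\pi(\p_x+\p_y)a/(x-y)$. So the same argument, with the slopes added as further Lipschitz functions, gives this bound on $H^1$. It therefore holds on $H^{1/2}$.

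For $g=\beta-b$, the bounds \eqref{small} and $|k'|\lesssim\jx^{-2}$ give $\|g'\|_\infty+\|(gk)'\|_\infty\lesssim\eta$. Proposition \ref{Plin} now yields
\begin{equation}\label{EN}
\frac d{dt}N_t(\varphi)\le C\eta N+C\eta N^{1/2}\|v\|_{H^{1/2}}+C\rho^2N^{1/2},
\end{equation}
where $N=N_1(\varphi)$. Next, $\p_tv=\mathcal Lv+\p_xr$. Since $a$ is symmetric,
\[
\int v\,\mathcal Lv=-\frac12\int v^2\p_x\beta-\frac1{2\pi}\iint a\,\frac{(v(x)-v(y))^2}{(x-y)^2}+\frac1\pi\iint v(x)\frac{v(x)-v(y)}{x-y}\,\p_xa.
\]
We have $a\ge c$ and $|\p_xa|\lesssim\langle x-y\rangle^{-1}$, so the last integral is $O(\|v\|_2\|v\|_{\dot H^{1/2}})$. Using $\|v\|_2^2\lesssim N^{1/2}\|v\|_{\dot H^{1/2}}$, we obtain
\begin{equation}\label{EL}
\frac d{dt}\big(t\|v\|_2^2\big)\le-c\|v\|_{H^{1/2}}^2+CN+C\rho^4.
\end{equation}
We add $\eta$ times \eqref{EL} to \eqref{EN}, and undo the scaling:
\[
t\mathcal E'(t)\le C\eta\,\mathcal E(t)+C\eta^{-1}\rho^4,\qquad\rho\le t\le T.
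\]
Here $C$ does not depend on $\eta$. We fix $\delta_1$ so that $C\eta\le\kappa$. Then $\mathcal E(t)\lesssim\rho^4(t/\rho)^\kappa$.

\emph{Step 5: conclusion.} With the time rescaled to $1$, we have shown that $\|w\|_2\lesssim\rho^{2-\kappa/2}$. All derivatives of $w$ are bounded, so the Gagliardo--Nirenberg inequality gives $\|\p_xw\|_\infty\lesssim\rho^{2-\kappa}$.

It remains to undo the translation of Step 1. If $F=0$, then $X=0$ by evenness. If $s>0$, the original $f_2$ satisfies $\p_xf_2(0)=0$ and $\p_xf_2(X)=-\p_xw(0)$, and $\p_x^2f_2\ge k'(0)/2$ between these points. So $|X|\lesssim\rho^{2-\kappa}$, and the estimate holds for the original solutions. When the data are equal we let $\rho\to0$. \qed

\subsection{Proof of Proposition \ref{Pexist}}
We may assume $f_0(0)=0$. Given $t_0>0$, mollify $(f_0'-s\sgn)(t_0\,\cdot)$ at unit scale, and subtract a multiple of a fixed bump function so that the result $g$ vanishes at $0$. Then $\|g^{(n)}\|_\infty\le C_n\varepsilon$ for $n\ge0$. We prescribe
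\begin{equation}\label{start}
h(x,t_0)=(k+g)(x/t_0),\qquad f(0,t_0)=0.
\end{equation}
As $t_0\to0$, these functions $f(\cdot,t_0)$ converge locally uniformly to $f_0$.

Let $f$ be a centered $\delta$-close solution on $[t_0,T]$ satisfying \eqref{start}. The bounds of Lemma \ref{Lsmooth}(2) and \eqref{close} hold, uniformly in $t_0$ and $T$. We first claim that
\begin{equation}\label{far}
|h(x,t)-s\sgn x|\le C_0\varepsilon+\Lambda(t/|x|)^{1/4},
\end{equation}
with $\Lambda$ independent of $\varepsilon$, $t_0$ and $T$. On $x>0$, we compare $w=\pm(h-s)-C_0\varepsilon$ with the barrier $\Theta$ for $\gamma=1/4$. For large $\Lambda$ we have $w<\Theta$ at $t=t_0$, and also on $x\le Rt$. The same holds near infinity, because $\epsilon'>0$. At a first contact point, Lemma \ref{Lbar} would give $\Lambda(t/x)^{1/4}\lesssim t/x$, which is false for large $\Lambda$. Letting $\epsilon'\to0$, and arguing in the same way for $x<0$, proves \eqref{far}.

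We next claim that $f$ is in fact $\delta/2$-close if $\varepsilon$ is small enough. Otherwise, after rescaling, there are $\varepsilon_j\to0$ and such solutions $f_j$ on $[t_j,1]$ with
\[
\|\p_xf_j(\cdot,1)-k\|_\infty>\delta/2.
\]
Along a subsequence, $t_j\to t_*\in[0,1]$. By \eqref{close}, we have either $t_*=1$ and $f_j(\cdot,1)\to F$, or else $f_j$ converges to a centered $\delta$-close solution on $(t_*,1]$ which equals $f_*$ at time $t_*$. In the second case we extend the limit by $f_*$ to earlier times. By \eqref{V0}, this gives a centered $\delta$-close solution on $(0,1]$ with datum $s|x|$, and by Proposition \ref{Puniq} it equals $f_*$. In both cases $\p_xf_j(\cdot,1)\to k$ locally uniformly. By \eqref{far} the convergence is uniform, a contradiction.

Finally, we solve from \eqref{start} by Lemma \ref{Lsmooth}(1), and center the solution at the nondegenerate zero of its slope. The quantity $\|h(t\,\cdot,t)-k\|_\infty$ is continuous in $t$, because both $h(x,t)$ and $k(x/t)$ have bounded derivatives along the flow of $-b$. By the second claim it never reaches $\delta$. The bounds of Lemma \ref{Lsmooth}(2) then allow us to continue the solution for all time. We let $t_0\to0$ along a subsequence. By \eqref{close}, the limit is a centered $\delta$-close solution on $(0,\infty)$ with datum $f_0$. \qed

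\end{document}
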